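# Optimal inapproximability of binary rank, nonnegative rank and communication complexity

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that for every $\varepsilon>0$ it is NP-hard to distinguish $n\times n$ Boolean matrices of deterministic communication complexity at most $\varepsilon\log n$ from those whose ones cannot be covered by fewer than $n^{1-\varepsilon}$ rectangles. This holds even for symmetric regular matrices of real rank at most $n^{\varepsilon}$.

Consequently, binary rank and nonnegative rank are NP-hard to approximate within $n^{1-\varepsilon}$, and deterministic communication complexity is NP-hard to approximate within any constant factor. Previously, NP-hardness was known for some constant factor for binary rank, and for constant additive error for communication complexity. Unless NP has randomized quasi-polynomial-time algorithms, we also rule out the factor $(\log n)^{1/6-\varepsilon}$ for communication complexity.

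## 1. Introduction

Let $M$ be an $n\times n$ matrix with entries in $\{0,1\}$. Its complement is $\overline M=J-M$, where $J$ is the all-one matrix. It is *regular* if all its row and column sums are equal. Besides the real rank $\operatorname{rk}(M)$, we consider four parameters.

- The *binary rank* $\operatorname{rk}_{\rm bin}(M)$ is the least number of all-one rectangles that partition the ones of $M$. It is the biclique partition number of the associated bipartite graph.
- The *Boolean rank* $\operatorname{rk}_{\mathbb B}(M)$ is the least number of all-one rectangles that cover the ones of $M$.
- The *nonnegative rank* $\operatorname{rk}_+(M)$ is the least number of nonnegative rank-one matrices with sum $M$.
- The *deterministic communication complexity* $D(M)$ is the least depth of a protocol tree that computes $M_{xy}$ when Alice holds $x$ and Bob holds $y$. Outputs are written at the leaves.

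Logarithms are to base 2. The following inequalities are standard:
$$
\operatorname{rk}_{\mathbb B}(M)\le \operatorname{rk}_+(M)\le \operatorname{rk}_{\rm bin}(M)\le 2^{D(M)},
\qquad \operatorname{rk}(M)\le \operatorname{rk}_+(M). \tag{1}
$$

Haviv and Parnas [HP22a] study two questions for a family of circulant block matrices. How far does the binary rank exceed the real rank? And, following Pullman [Pul88], how does the binary rank of a regular matrix compare with that of its complement? Behind these questions lies the general problem of estimating the binary rank of a given matrix. The corresponding problem for $D(M)$ goes back to Yao [Yao79]. We determine the approximability of both.

To *approximate within a factor $\gamma$* means to output a number between the true value and $\gamma$ times the true value. The whole matrix is the input.

### 1.1 Previous results

**Binary rank.** Exact computation is NP-hard by Jiang and Ravikumar [JR93]. Their reduction gives hardness for some constant factor greater than 1, as observed in [HIL25]. Chalermsook, Heydrich, Holm and Karrenbauer [CHHK14] proved $n^{1-\varepsilon}$-hardness for the Boolean rank. They claimed the same for the binary rank, but later reported a flaw in that argument; see the 2026 survey of Parnas [Par26]. That survey gives an algorithm with ratio $O(n/\log^2 n)$.

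**Nonnegative rank.** Exact computation is NP-hard by Vavasis [Vav09]; see also Shitov [Shi16]. We know of no earlier hardness result for a superconstant factor.

**Communication complexity.** Kushilevitz and Weinreb [KW09] ruled out a factor of about $1.1$ under cryptographic assumptions. Exact computation was proved NP-hard by Hirahara, Ilango and Loff [HIL25] and, independently, by Gaspers, He and Mackenzie [GHM]. The current version of [GHM] proves NP-hardness for every constant additive error. It also rules out additive error $c\log n/\log\log n$ for small $c>0$, assuming the randomized exponential time hypothesis. Both papers leave open NP-hardness for any fixed multiplicative factor greater than 1.

### 1.2 New results

**Theorem 1.** *For every $0<\varepsilon<1$ there is a deterministic polynomial-time algorithm that maps a Boolean formula $\Phi$ to a symmetric regular $n\times n$ Boolean matrix $M$ with $\operatorname{rk}(M)\le n^\varepsilon$, such that:*

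- *if $\Phi$ is satisfiable, then $D(M)\le\varepsilon\log n$;*
- *if $\Phi$ is unsatisfiable, then $\operatorname{rk}_{\mathbb B}(M)\ge n^{1-\varepsilon}$.*

The gap spans the whole first chain in (1), so it applies to every parameter in that chain at once.

**Corollary 2.** *For all $0<\varepsilon<1$ and $C\ge1$, the following tasks are NP-hard for $n\times n$ Boolean matrices.*

1. *Approximating the binary rank, or the nonnegative rank, within a factor $n^{1-\varepsilon}$.*
2. *Approximating $D(M)$ within a factor $C$.*
3. *Distinguishing $\operatorname{rk}_{\rm bin}(M)\le(1+\varepsilon)\operatorname{rk}(M)$ from $\operatorname{rk}_{\rm bin}(M)\ge n^{1-\varepsilon}\operatorname{rk}(M)$.*

The exponent in part 1 is optimal, because the factor $n$ is trivial. Part 2 is also optimal as an NP-hardness statement, unless NP has subexponential-time algorithms (Proposition 9).

Quasi-polynomial-time reductions give growing factors. In particular, they give hardness "up to a small exponent", which [HIL25] proposed as a long-term goal.

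**Theorem 3.** *Assume $\mathrm{NP}\not\subseteq\mathrm{BPTIME}(2^{\operatorname{polylog} n})$, and let $0<\varepsilon<1/6$. No polynomial-time algorithm distinguishes*
$$
D(M)\le(\log n)^{5/6+\varepsilon}\qquad\text{from}\qquad \operatorname{rk}_{\mathbb B}(M)\ge n^{1/5}.
$$
*Consequently, no polynomial-time algorithm approximates $D(M)$ within a factor $(\log n)^{1/6-\varepsilon}$, or always outputs a number between $D(M)$ and $D(M)^{6/5-\varepsilon}$.*

Finally, the comparison in Pullman's question is hard even when a small partition of the matrix is supplied.

**Theorem 4.** *Let $0<\varepsilon<1/5$. Given a regular $n\times n$ Boolean matrix $M$ and a partition of its ones into at most $n^\varepsilon$ rectangles, it is NP-hard to distinguish $\operatorname{rk}_{\rm bin}(\overline M)\le n^\varepsilon$ from $\operatorname{rk}_{\rm bin}(\overline M)\ge n^{1/5}$.*

### 1.3 The idea

Suppose Alice and Bob hold vertices of a graph $G$ that are promised to be equal or adjacent. Deciding which case holds costs about $\log\chi(G)$ bits, and this quantity is hard to approximate. The difficulty is to remove the promise. A reduction must fill in the other entries without knowing a good coloring, and a short protocol must then get those entries right too.

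We give the players many vertices each, and combine the comparisons using an *unambiguous* DNF with short terms. Any proper coloring lets the players make all the comparisons cheaply, with arbitrary answers where the promise fails. By unambiguity, these answers leave at most one candidate term. The players check that term using the actual vertices, which is cheap because the term is short. The output therefore does not depend on the coloring.

For the lower bound we prove a lifting lemma that works for every graph with small independence number. A point–line incidence bound then enlarges the resulting polynomial gap to $n^{1-\varepsilon}$.

## 2. Notation and cited results

Graphs are simple. For a graph $H$, let $A_H$ be its adjacency matrix and put
$$M_H=J-A_H .$$
The diagonal entries of $M_H$ are ones. If $X\times Y$ is an all-one rectangle of $M_H$, then $X\cap Y$ is independent in $H$. A cover of the ones thus gives a cover of the vertices by independent sets, so
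$$
\operatorname{rk}_{\mathbb B}(M_H)\ge\chi(H)\ge |V(H)|/\alpha(H). \tag{2}
$$

The proofs use three results from the literature.

**Theorem A** (Feige–Kilian [FK98], derandomized by Zuckerman [Zuc07]). *For every $0<\eta<1/2$ there is a deterministic polynomial-time map from formulas $\Phi$ to $N$-vertex graphs $G$ such that $\chi(G)\le N^\eta$ if $\Phi$ is satisfiable, and $\alpha(G)\le N^\eta$ otherwise.*

This is the gap established in Zuckerman's proof of the inapproximability of the chromatic number. That proof works with the fractional chromatic number, which is within a factor $1+\ln N$ of $\chi$.

We may assume that $N$ exceeds any prescribed constant: a smaller instance can be decided directly and replaced by a large edgeless or complete graph. Our constructions only increase sizes, so we freely use inequalities that hold for large $N$.

**Theorem B** (Khot–Ponnuswami [KP06]). *Let $0<\gamma<1/4$. If the chromatic number of $N$-vertex graphs can be approximated within a factor $N/2^{(\log N)^{3/4+\gamma}}$ in quasi-polynomial time, then $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{\operatorname{polylog} n})$.*

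This is usually stated for polynomial-time algorithms. It is proved by a randomized quasi-polynomial-time reduction, which gives the form above. We use it only for Theorem 3.

**Theorem C** (Stevens–de Zeeuw [SdZ17], Vinh [Vin11]). *Let $p$ be prime and $1\le K\le p^{7/4}$. Any set of at most $K$ points and any set of at most $K$ lines in $\mathbb F_p^2$ have $O(K^{22/15})$ incidences, with an absolute implied constant.*

Stevens and de Zeeuw prove this bound when $K^{11}\ll p^{15}$, which covers $K\le p^{4/3}$. For $p^{4/3}\le K\le p^{7/4}$, Vinh's bound $K^2/p+p^{1/2}K$ is at most $K^{10/7}+K^{11/8}\le 2K^{22/15}$.

## 3. An unambiguous DNF

Unambiguous DNFs with large zero-certificates were developed in [Göö15, BBGJK21]. The following optimal version is due to Pabbaraju [Pab26]. We include a minor variant of the proof given there, to fix the constants.

**Lemma 5.** *Let $s\ge2$ and $m=s^2$. There are an $m$-element set $U$ and a family $\mathcal T$ of fewer than $4^s$ pairs $(P,Q)$ of disjoint subsets of $U$, called terms, with the following properties.*

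- **(T1)** *Every term has $P\neq\emptyset$ and $|P|+|Q|\le6s$.*
- **(T2)** *For every $Y\subseteq U$, at most one term has $P\subseteq Y$ and $Q\cap Y=\emptyset$.*
- **(T3)** *For every $Z\subseteq U$ with $|Z|\le m/2$, some term has $P\cap Z=\emptyset$.*

*The family can be found deterministically in time $2^{O(s^2\log s)}$.*

*Proof.* Choose independent uniformly random permutations $\pi_t$ of $[s]$, one for each $t\in\mathbb Z_s$. For $W\subseteq[s]$ with $|W|\ge s/2$, put
$$\tau_t(W)=\min\{a:\pi_t(a)\in W\}.$$
We have $\Pr[\tau_t(W)>a]\le2^{-a}$ for every integer $a\ge0$. Comparing with a geometric random variable gives
$$\mathbb E\,(3/2)^{\tau_t(W)}\le\sum_{a\ge1}(3/4)^a=3.$$
By independence and Markov's inequality,
$$
\Pr\Big[\sum_t\tau_t(W)>5s\Big]\le3^s(2/3)^{5s}=(32/81)^s<2^{-s}.
$$
So some choice of permutations has $\sum_t\tau_t(W)\le5s$ for all such $W$. Find one by exhaustive search.

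Let $U=\mathbb Z_s\times[s]$. For each $i\in\mathbb Z_s$ and each $W\subseteq[s]$ with $|W|\ge s/2$, define a term by
$$
P=\{i\}\times W,\qquad
Q=\big(\{i\}\times([s]\setminus W)\big)\cup\{(j,\pi_{i+j}(a)): j\ne i,\ 1\le a\le\tau_{i+j}(W)\}.
$$
There are at most $s2^s<4^s$ terms, and (T1) holds by the choice of permutations.

For (T2), take distinct terms $(P,Q)$ and $(P',Q')$, arising from $(i,W)$ and $(j,W')$. It suffices to show that $P\cap Q'$ or $P'\cap Q$ is nonempty. If $i=j$, use an element of the symmetric difference of $W$ and $W'$. If $i\neq j$, put $t=i+j$ and assume by symmetry that $\tau_t(W)\le\tau_t(W')$. Then $(i,\pi_t(\tau_t(W)))\in P\cap Q'$.

For (T3), some set $\{i\}\times[s]$ contains at most $s/2$ elements of $Z$. Take $W=\{a:(i,a)\notin Z\}$. ∎

## 4. The main construction

Fix $s$, $m$, $U$ and $\mathcal T$ as in Lemma 5. Let $G=(V,E)$ be a graph with $N\ge2$ vertices. We define a graph $H=H_s(G)$ on the vertex set
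$$V^{U\times\{1,2\}},\qquad\text{of size } n=N^{2m}.$$
Thus a vertex $x$ of $H$ holds two vertices $x_{u,1},x_{u,2}$ of $G$ for each *block* $u\in U$. Given two vertices $x,y$ of $H$, call a block $u$

- *adjacent* if $x_{u,1}y_{u,1}\in E$ **and** $x_{u,2}y_{u,2}\in E$;
- *touching* if $x_{u,1}=y_{u,1}$ **or** $x_{u,2}=y_{u,2}$.

A block cannot be both, and it may be neither. The pair $(x,y)$ *satisfies* a term $(P,Q)$ if every block of $P$ is adjacent and every block of $Q$ is touching.

Join $x$ and $y$ in $H$ if $(x,y)$ satisfies some term. This relation is symmetric. It has no loops because every $P$ is nonempty.

**Proposition 6.** *The graph $H=H_s(G)$ has the following properties.*

1. *The ones of $A_H$ can be partitioned into fewer than $N^{14s}$ rectangles.*
2. $D(M_H)\le 2m\log\chi(G)+14s\log N+3$.
3. $\alpha(H)\le n\,\big(2m\,\alpha(G)/N\big)^{m/2}$.

*The graph and the partition can be computed in time $2^{O(s^2\log s)}n^{O(1)}$.*

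*Proof of part 1.* Apply (T2) with $Y$ the set of adjacent blocks. This shows that every pair $(x,y)$ satisfies at most one term.

A *view* consists of a term $(P,Q)$ and an assignment of vertices of $G$ to the coordinates in $(P\cup Q)\times\{1,2\}$. By (T1), there are fewer than $4^sN^{12s}\le N^{14s}$ views.

Fix a view, and consider the pairs $(x,y)$ such that $x$ extends its assignment and $(x,y)$ satisfies its term. These pairs form a rectangle, because once the assignment is fixed, satisfying the term is a condition on $y$ alone. The rectangles of all views partition the ones of $A_H$. Both $H$ and this partition can be computed directly from the definitions in the stated time.

*Proof of part 2.* Fix a proper coloring $c$ of $G$ with $\chi(G)$ colors. Alice sends the colors of all $2m$ entries of $x$. Bob computes
$$
Y=\{u\in U: c(x_{u,1})\ne c(y_{u,1})\ \text{ and }\ c(x_{u,2})\ne c(y_{u,2})\}.
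$$
Every adjacent block lies in $Y$, and no touching block does. Hence any term satisfied by $(x,y)$ has $P\subseteq Y$ and $Q\cap Y=\emptyset$. By (T2), at most one term meets this condition.

If there is no such term, Bob says so, and $x,y$ are nonadjacent. Otherwise he sends the view consisting of this term and his entries in its blocks. Alice checks whether the term is satisfied and announces the answer.

Bob has at most $N^{14s}$ possible messages. The total cost is at most $\lceil2m\log\chi(G)\rceil+\lceil14s\log N\rceil+1$.

*Proof of part 3.* We adapt the projection-and-pruning method of Raz and McKenzie [RM99]; see [LM19] for lifting with the equality gadget. The spare coordinate in each block plays a role similar to "stifling" in [CMSS23].

Put $\theta=2m\,\alpha(G)$. We may assume $\theta<N$, since otherwise the bound is trivial. Let $S\subseteq V(H)$ have size
$$|S|>n(\theta/N)^{m/2}. \tag{3}$$
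We find an edge of $H$ inside $S$. For a set $I$ of coordinates, write $S_I$ for the projection of $S$ onto $I$.

**Step 1: discard coordinates.** Start with $I=U\times\{1,2\}$. Call a block *intact* if both of its coordinates lie in $I$. As long as some coordinate $k$ of an intact block satisfies
$$|S_I|\le\theta\,|S_{I\setminus\{k\}}|,$$
remove $k$ from $I$.

Let $I$ now be the final set, and let $Z$ be the set of blocks that are no longer intact. Each block of $Z$ has lost exactly one coordinate. In particular, *every block still has a coordinate in $I$*. Moreover,
$$
|S|\le\theta^{|Z|}|S_I|\le\theta^{|Z|}N^{2m-|Z|}=n(\theta/N)^{|Z|}.
$$
By (3), $|Z|<m/2$. By (T3), there is a term $(P,Q)$ such that all blocks of $P$ are intact. Put $F=P\times\{1,2\}\subseteq I$. Since the process has stopped,
$$
|S_{I\setminus\{k\}}|<|S_I|/\theta\qquad\text{for every }k\in F. \tag{4}
$$

**Step 2: discard points.** For $k\in F$, call $w,w'\in V^I$ *$k$-neighbors* if they agree outside $k$ and $w_kw'_k\in E$.

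Start with $T=S_I$. As long as there are $w\in T$ and $k\in F$ such that $w$ has no $k$-neighbor in $T$, remove $w$ from $T$. Charge this removal to the pair $(k,\,w|_{I\setminus\{k\}})$.

Suppose that $w$ and $w'$ are charged to the same pair, and that $w$ is removed first. They differ only at $k$. Since $w'$ was still in $T$ when $w$ was removed, $w_kw'_k\notin E$. So the points charged to one pair have distinct $k$-th entries, and these entries form an independent set in $G$. Each pair is therefore charged at most $\alpha(G)$ times.

By (4), the number of removed points is at most
$$
\alpha(G)\sum_{k\in F}|S_{I\setminus\{k\}}|<\alpha(G)\cdot 2m\cdot\frac{|S_I|}{\theta}=|S_I|.
$$
Hence the final set $T$ is nonempty. Every point of $T$ has a $k$-neighbor in $T$ for every $k\in F$.

**Step 3: find the edge.** Start from any $w\in T$. For each $k\in F$ in turn, move to a $k$-neighbor in $T$. Each coordinate of $F$ changes exactly once. The final point $w'$ therefore satisfies
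$$
w_kw'_k\in E\quad(k\in F),\qquad w_k=w'_k\quad(k\in I\setminus F).
$$
Choose $x,y\in S$ that project to $w,w'$. Every block of $P$ is adjacent for $(x,y)$. Every block outside $P$ has a coordinate in $I\setminus F$, so it is touching, whatever the values of $x$ and $y$ on the discarded coordinates. Thus $(x,y)$ satisfies $(P,Q)$, and $xy$ is an edge of $H$. ∎

This already gives a polynomial gap for the ranks, and an arbitrarily large constant gap for $D$.

**Proposition 7.** *For every $\delta>0$ there is a deterministic polynomial-time algorithm that maps a formula $\Phi$ to an $n$-vertex graph $H$ and a partition of the ones of $A_H$ into $r$ rectangles, such that:*

- *always $\operatorname{rk}(M_H)\le r+1\le n^\delta$;*
- *if $\Phi$ is satisfiable, then $D(M_H)\le\delta\log n$;*
- *if $\Phi$ is unsatisfiable, then $\alpha(H)\le n^{0.79}$.*

*Proof.* Fix an integer $s\ge\max(2,21/\delta)$, and let $\eta=\min(\delta/3,1/10)$. Take $G$ from Theorem A and let $H=H_s(G)$. As $s$ is constant, this takes polynomial time.

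By Proposition 6(1), $r+1\le N^{14s}=n^{7/s}\le n^{\delta/3}$. Since $M_H=J-A_H$, its rank is at most $r+1$.

If $\Phi$ is satisfiable, Proposition 6(2) gives
$$D(M_H)\le(\eta+7/s)\log n+3\le\delta\log n.$$

If $\Phi$ is unsatisfiable, then $2m\,\alpha(G)/N\le2mN^{-0.9}\le N^{-0.84}$. Proposition 6(3) gives $\alpha(H)\le nN^{-0.42m}=n^{0.79}$. ∎

## 5. Reaching the optimal exponent

The next step uses the point–line condenser of Zuckerman [Zuc07] as a graph product.

**Lemma 8.** *There is a deterministic polynomial-time map from graphs $H$ on $n\ge64$ vertices to graphs $H'$ on $n'$ vertices, with $n\le n'\le n^{3/2}$, such that*
$$
D(M_{H'})\le2D(M_H),\qquad \operatorname{rk}(M_{H'})\le\operatorname{rk}(M_H)^2.
$$
*Moreover, for every fixed $0<\rho\le0.79$ and all sufficiently large $n$, if $\alpha(H)\le n^\rho$ then $\alpha(H')\le(n')^{0.98\rho}$.*

*Proof.* Choose a prime $p$ with $\sqrt n/2\le p\le\sqrt n$, and identify $\mathbb F_p^2$ with any $p^2$ vertices of $H$. The vertex set of $H'$ is $\mathbb F_p^3$, so $n\le n'=p^3\le n^{3/2}$. Define
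$$
\phi(a,b,c)=(a,b),\qquad \psi(a,b,c)=(c,\,ac+b).
$$
Join $v$ and $v'$ in $H'$ if $\phi(v)\phi(v')$ or $\psi(v)\psi(v')$ is an edge of $H$. Then
$$
M_{H'}(v,v')=M_H(\phi(v),\phi(v'))\cdot M_H(\psi(v),\psi(v')).
$$
Two runs of a protocol for $M_H$ compute this product. The rank bound holds because rank is submultiplicative under entrywise products.

Suppose $\alpha(H)\le n^\rho$, and let $S$ be independent in $H'$. Then $\phi(S)$ and $\psi(S)$ are independent in $H$. Each has size at most $n^\rho\le4p^{2\rho}\le p^{7/4}$.

Regard $(a,b)\in\phi(S)$ as the line $\{(z,az+b):z\in\mathbb F_p\}$, and regard $\psi(S)$ as a set of points. The map $v\mapsto(\phi(v),\psi(v))$ injects $S$ into the set of incidences between these lines and points. By Theorem C,
$$
|S|=O\big(p^{44\rho/15}\big)=O\big((n')^{44\rho/45}\big).
$$
Since $44/45<0.98$, the claim follows. ∎

**Proof of Theorem 1.** Choose a positive integer $t$ with $0.79\cdot0.98^t\le\varepsilon/2$, and put $\delta=\varepsilon/2^{t+1}$. Apply Proposition 7, and then apply Lemma 8 a total of $t$ times. As $t$ is constant, this takes polynomial time.

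Let $H$ be the final graph and $h$ its number of vertices. The number of vertices never decreases along the way. Therefore:

- always $\operatorname{rk}(M_H)\le h^{\varepsilon/2}$;
- if $\Phi$ is satisfiable, then $D(M_H)\le(\varepsilon/2)\log h$;
- if $\Phi$ is unsatisfiable, then $\alpha(H)\le h^{\varepsilon/2}$.

Output the matrix
$$
M=\begin{pmatrix}M_H&A_H\\A_H&M_H\end{pmatrix}
$$
of order $n=2h$. It is symmetric and has exactly $h$ ones in every row and column. From
$$
2M-J=\begin{pmatrix}1&-1\\-1&1\end{pmatrix}\otimes(2M_H-J)
$$
we get $\operatorname{rk}(M)\le\operatorname{rk}(M_H)+2\le n^\varepsilon$.

The players can identify their block of $M$ with two bits. So in the satisfiable case, $D(M)\le D(M_H)+2\le\varepsilon\log n$. In the unsatisfiable case, (2) gives
$$
\operatorname{rk}_{\mathbb B}(M)\ge\operatorname{rk}_{\mathbb B}(M_H)\ge h^{1-\varepsilon/2}\ge n^{1-\varepsilon}. \qquad ∎
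$$

**Proof of Corollary 2.** Apply Theorem 1 with a parameter $\beta$. By (1), the binary and nonnegative ranks are at most $n^\beta$ in the satisfiable case and at least $n^{1-\beta}$ otherwise. The corresponding bounds for $D$ are $\beta\log n$ and $(1-\beta)\log n$. Taking $\beta$ small proves parts 1 and 2.

For part 3, take $\beta=\varepsilon/4$ and $q=\lceil n^{2\beta}\rceil$. Let $M'$ be the direct sum of $M$ and the $q\times q$ identity matrix. Its order is at most $2n$, and $q\le\operatorname{rk}(M')\le2q$. In the satisfiable case,
$$\operatorname{rk}_{\rm bin}(M')\le q+n^\beta\le(1+\varepsilon)q.$$
In the unsatisfiable case,
$$\operatorname{rk}_{\rm bin}(M')\ge n^{1-\beta}\ge(2n)^{1-\varepsilon}\cdot2q.\qquad ∎$$

## 6. Growing factors for communication complexity

**Proof of Theorem 3.** Let $G$ be a graph on $N$ vertices, with $N$ large. Put
$$
L=\log N,\qquad K=2^{L^{3/4+\varepsilon}},\qquad s=\lceil L^{1/4}\rceil,\qquad H=H_s(G).
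$$
The order $n$ of $M_H$ satisfies $\log n=2s^2L=\Theta(L^{3/2})$. So $M_H$ can be constructed in time quasi-polynomial in $N$.

If $\chi(G)\le K$, then Proposition 6(2) gives
$$
D(M_H)=O(L^{5/4+\varepsilon})\le(\log n)^{5/6+\varepsilon}.
$$

Suppose instead that $\chi(G)\ge N/K$. Then some nonempty $W\subseteq V(G)$ has $\alpha(G[W])<N^{-0.9}|W|$. Indeed, otherwise repeatedly removing a largest independent set would color $G$ with at most $N^{0.9}\ln N+1<N/K$ colors.

The graph $H_s(G[W])$ is an induced subgraph of $H$. Applying Proposition 6(3) and (2) to it gives
$$
\operatorname{rk}_{\mathbb B}(M_H)\ge\Big(\frac{N^{0.9}}{2s^2}\Big)^{s^2/2}\ge N^{0.4s^2}=n^{1/5}.
$$

An algorithm as in the theorem would thus distinguish $\chi(G)\le K$ from $\chi(G)\ge N/K$ in quasi-polynomial time. Run it on an arbitrary $G$. Output $N/K$ if it reports the first case, and $N$ otherwise. This approximates $\chi(G)$ within a factor $N/K$, contradicting Theorem B.

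The two consequences follow by applying the first assertion with a smaller $\varepsilon$, since $\operatorname{rk}_{\mathbb B}(M)\ge n^{1/5}$ implies $D(M)\ge\frac15\log n$. ∎

The next proposition explains why growing factors call for superpolynomial reductions. Its proof adapts the basis-guessing algorithm for binary rank of Chandran, Issac and Karrenbauer [CIK16].

**Proposition 9.** *For every fixed $C\ge1$, one can approximate $D(M)$ within a factor $C$ in time $2^{O(n^{2/C})}$. Hence, if approximating $D(M)$ within some factor $C(n)\to\infty$ is NP-hard, then $\mathrm{NP}\subseteq\bigcap_{\delta>0}\mathrm{DTIME}(2^{n^\delta})$.*

*Proof.* We first show how to decide whether $D(M)\le d$ in time $2^{O(r^2+r\log n)}$, where $r=2^d$.

Enumerate the complete binary trees of depth $d$ with an owner at each internal node and an output at each leaf. There are at most $2^{2r}$ of them. Fix one. A *strategy* for a player assigns a bit to each node that the player owns, so each player has at most $2^r$ strategies.

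For a strategy $\sigma$ of Alice, let $a_\sigma\in\{0,1\}^r$ indicate the leaves with output 1 that are consistent with $\sigma$. Define $b_\tau$ similarly for Bob. The output under $\sigma$ and $\tau$ is $\langle a_\sigma,b_\tau\rangle$. We must decide whether strategies can be assigned to all rows and columns so that these inner products equal the entries of $M$.

Write $M_x$ for row $x$ of $M$. Enumerate all lists $(x_1,\sigma_1),\dots,(x_r,\sigma_r)$ of rows with strategies. Accept if some list passes both of the following tests.

- For every row $x$ there is a strategy $\sigma$ such that $(a_\sigma,M_x)$ lies in the real span of the vectors $(a_{\sigma_i},M_{x_i})$.
- For every column $y$ there is a strategy $\tau$ such that $\langle a_{\sigma_i},b_\tau\rangle=M_{x_iy}$ for all $i$.

If both tests pass, linearity gives $\langle a_\sigma,b_\tau\rangle=M_{xy}$ for all $x$ and $y$, so we have a correct protocol. Conversely, given a correct protocol, choose $r$ rows, possibly with repetitions, whose vectors $a_\sigma$ span those of all rows. This list passes both tests. There are at most $(n2^r)^r$ lists, which gives the claimed running time.

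Now let $B=\lceil\log n\rceil+1$, so that $D(M)\le B$. Test all integers $d\le B/C$. Output the least successful $d$ if there is one, and $B$ otherwise. This is a $C$-approximation. Every test has $r\le(4n)^{1/C}$, so the time is $2^{O(n^{2/C})}$.

For the last assertion, compose the assumed polynomial-time reduction with this algorithm, taking the constant $C$ arbitrarily large. ∎

## 7. Regular matrices and their complements

A block circulant construction makes any matrix regular, at a quadratic cost in binary rank.

**Lemma 10.** *Let $A$ be an $h\times h$ Boolean matrix, given with a partition of its ones into $r$ rectangles. In polynomial time one can construct a regular matrix $M$ of order $(r+1)h$ that contains $A$ as a submatrix, together with a partition of its ones into at most $3r(r+1)$ rectangles. Moreover,*
$$D(M)\le D(A)+2\log(r+1)+4.$$

*Proof.* Write $A=R_1+\dots+R_r$, where the $R_t$ are the indicator matrices of the rectangles. Put $B_0=A$, and $B_t=J-R_t$ for $1\le t\le r$. Let $M$ be the block matrix whose $(i,j)$ block is $B_{j-i}$, for $i,j\in\mathbb Z_{r+1}$.

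Since $\sum_tB_t=rJ$, every row and column of $M$ has exactly $rh$ ones. For $t\ge1$, the ones of $B_t$ split into at most two rectangles. So each block row needs at most $3r$ rectangles.

To compute $M$, the players exchange their block indices. They then compute an entry of $A$, or an entry of some $J-R_t$, and the latter costs at most two bits. ∎

**Proof of Theorem 4.** Apply Proposition 7 with $\delta=\varepsilon/4<1/20$, obtaining a graph $H$ on $h$ vertices. Apply Lemma 10 to $A_H$. The resulting regular matrix $M$ has order $n$ with $h\le n\le h^{1.05}$. It comes with a partition of its ones into at most $3h^{2\delta}\le n^\varepsilon$ rectangles.

If $\Phi$ is satisfiable, then $D(\overline M)=D(M)\le3\delta\log h+4$. By (1), $\operatorname{rk}_{\rm bin}(\overline M)\le16h^{3\delta}\le n^\varepsilon$.

If $\Phi$ is unsatisfiable, note that $\overline M$ contains $M_H$. By (1) and (2), $\operatorname{rk}_{\rm bin}(\overline M)\ge h^{0.21}\ge n^{1/5}$. ∎

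**Remark.** Lemma 10 also gives the sharp extremal answer to Pullman's question. For infinitely many $s$, Pabbaraju [Pab26] constructs graphs with biclique partition number $2^{O(s)}$ and chromatic number $2^{\Omega(s^2)}$. Applying Lemma 10 to their adjacency matrices and using (2), we obtain regular matrices with
$$
\operatorname{rk}_{\rm bin}(M)\le2^{O(s)},\qquad \operatorname{rk}_{\mathbb B}(\overline M)\ge2^{\Omega(s^2)}.
$$
This removes the lower-order factors in the exponent of the separation in [HP22b]. It matches the upper bound $D(M)=O(\log^2\operatorname{rk}_{\rm bin}(M))$ of Yannakakis [Yan91].

## References

- [BBGJK21] K. Balodis, S. Ben-David, M. Göös, S. Jain, R. Kothari. Unambiguous DNFs and Alon–Saks–Seymour. FOCS 2021.
- [CHHK14] P. Chalermsook, S. Heydrich, E. Holm, A. Karrenbauer. Nearly tight approximability results for minimum biclique cover and partition. ESA 2014.
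- [CIK16] S. Chandran, D. Issac, A. Karrenbauer. On the parameterized complexity of biclique cover and partition. IPEC 2016.
- [CMSS23] A. Chattopadhyay, N. Mande, S. Sanyal, S. Sherif. Lifting to parity decision trees via stifling. ITCS 2023.
- [FK98] U. Feige, J. Kilian. Zero knowledge and the chromatic number. *J. Comput. System Sci.* 57 (1998).
- [GHM] S. Gaspers, T. Z. He, S. Mackenzie. NP-hardness and additive inapproximability of deterministic communication complexity. arXiv:2508.05597.
- [Göö15] M. Göös. Lower bounds for clique vs. independent set. FOCS 2015.
- [HIL25] S. Hirahara, R. Ilango, B. Loff. Communication complexity is NP-hard. arXiv:2507.10426.
- [HP22a] I. Haviv, M. Parnas. The binary rank of circulant block matrices. arXiv:2204.08942.
- [HP22b] I. Haviv, M. Parnas. On the binary and Boolean rank of regular matrices. MFCS 2022.
- [JR93] T. Jiang, B. Ravikumar. Minimal NFA problems are hard. *SIAM J. Comput.* 22 (1993).
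- [KP06] S. Khot, A. K. Ponnuswami. Better inapproximability results for MaxClique, chromatic number and Min-3Lin-Deletion. ICALP 2006.
- [KW09] E. Kushilevitz, E. Weinreb. On the complexity of communication complexity. STOC 2009.
- [LM19] B. Loff, S. Mukhopadhyay. Lifting theorems for equality. STACS 2019.
- [Pab26] C. Pabbaraju. Optimal unambiguous DNFs and Alon–Saks–Seymour. arXiv:2608.02533.
- [Par26] M. Parnas. Mathematical and computational perspectives on the Boolean and binary rank and their relation to the real rank. arXiv:2601.13900.
- [Pul88] N. J. Pullman. Ranks of binary matrices with constant line sums. *Linear Algebra Appl.* 104 (1988).
- [RM99] R. Raz, P. McKenzie. Separation of the monotone NC hierarchy. *Combinatorica* 19 (1999).
- [SdZ17] S. Stevens, F. de Zeeuw. An improved point-line incidence bound over arbitrary fields. *Bull. London Math. Soc.* 49 (2017).
- [Shi16] Y. Shitov. The nonnegative rank of a matrix: hard problems, easy solutions. arXiv:1605.04000.
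- [Vav09] S. A. Vavasis. On the complexity of nonnegative matrix factorization. *SIAM J. Optim.* 20 (2009).
- [Vin11] L. A. Vinh. The Szemerédi–Trotter type theorem and the sum-product estimate in finite fields. *European J. Combin.* 32 (2011).
- [Yan91] M. Yannakakis. Expressing combinatorial optimization problems by linear programs. *J. Comput. System Sci.* 43 (1991).
- [Yao79] A. C. Yao. Some complexity questions related to distributive computing. STOC 1979.
- [Zuc07] D. Zuckerman. Linear degree extractors and the inapproximability of Max Clique and Chromatic Number. *Theory of Computing* 3 (2007).
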